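\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem*{question}{Question}

\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cE}{\mathcal E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\cF}{\mathcal F}
\newcommand{\bE}{\mathbf E}
\newcommand{\bP}{\mathbf P}
\newcommand{\bF}{\mathbf F}
\newcommand{\fK}{\mathfrak K}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fp}{\mathfrak p}
\DeclareMathOperator{\ev}{ev}
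\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}

\title{On the algebraic independence of values of $E$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\sloppy

\begin{abstract}
We prove that Siegel's theorem on the values of the Bessel function $J_0$ extends to every $E$-function $f$ that is not an exponential polynomial. There are an integer $m$ and a finite set $S$ such that $f(\alpha_1),\ldots,f(\alpha_n)$ are algebraically independent whenever the $\alpha_i$ are algebraic numbers outside $S$ with distinct $m$-th powers. We also give independence theorems for several $E$-functions at arbitrarily many points, and we treat all entire hypergeometric series with rational parameters. The proofs use derivations of the ring of values that come from differential Galois theory.
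\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec:intro}

Let $\Qb\subset\CC$ be the field of algebraic numbers. An \emph{$E$-function} is a series $f=\sum a_nx^n/n!\in\Qb[[x]]$ that satisfies a nonzero linear differential equation over $\Qb(x)$, and for which the Galois conjugates of $a_n$ and the least common denominator of $a_0,\ldots,a_n$ grow at most geometrically. Standard examples are $e^x$ and the Bessel function $J_0$.

Roques and Singer \cite{RS} used differential Galois theory to study the algebraic relations between two holonomic functions, with hypergeometric series as a main application. For $E$-functions, such relations matter because they govern the relations between values. This paper deals with that arithmetic problem.

\begin{question}
Let $f$ be an $E$-function and let $\alpha_1,\ldots,\alpha_n$ be algebraic numbers. When are $f(\alpha_1),\ldots,f(\alpha_n)$ algebraically independent?
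\end{question}

For $f=e^x$, the answer is the Lindemann--Weierstrass theorem. The model for other functions comes from the memoir in which $E$-functions were introduced.

\begin{thm}[Siegel \cite{Siegel}]\label{thm:siegel}
If $\alpha_1^2,\ldots,\alpha_n^2$ are distinct nonzero algebraic numbers, then $J_0(\alpha_1),\ldots,J_0(\alpha_n)$ are algebraically independent.
\end{thm}

Once $f$ and the points are given, the Siegel--Shidlovskii theorem \cite{Shid} and its refinements \cite{Beukers,Andre14,AF24} turn the Question into a problem about the functions $f(\alpha_ix)$ and their derivatives. That problem has been solved for many hypergeometric functions, under conditions on the parameters or on the points (see \cite{Shid,BBH,Salikhov} and the discussion in \cite{Delaygue}). For an arbitrary $E$-function, the strongest statement we know is Delaygue's \cite{Delaygue}: transcendental values $f(\alpha_i)$ are \emph{linearly} independent over $\Qb$, together with $1$, if the ratios $\alpha_i/\alpha_j$ avoid an explicit finite set. Adamczewski and Faverjon \cite[Section 1]{AF26} also mention recent work of Adamczewski, Bell and Delaygue on the algebraic independence of subfamilies of values of a differential system. We have not seen that work and make no comparison with it.

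Our main result is that Theorem~\ref{thm:siegel} holds for all $E$-functions, apart from the obvious exceptions. By an \emph{exponential polynomial} we mean a finite sum $\sum r_\rho(x)e^{\rho x}$ with $\rho\in\Qb$ and $r_\rho\in\Qb[x,1/x]$. Negative powers are allowed so as to include functions like $(e^x-1)/x$. We set
$$
\bP=\Qb[e^\rho:\rho\in\Qb],\qquad \bF=\Frac\bP .
$$
Let $L_f$ be the minimal differential operator of $f$ over $\Qb(x)$. The \emph{exponents} of $f$ are the numbers $\rho$ for which $L_f$ has a nonzero formal solution $e^{\rho x}u$ at infinity, where $u$ is built from power series in $1/x$, rational powers of $x$ and $\log x$. They form a finite subset of $\Qb$. We write $\Delta(f)$ for the set of nonzero differences of two exponents.

\begin{thm}[Proved in Section~\ref{sec:one}]\label{thm:main}
Let $f$ be an $E$-function that is not an exponential polynomial. Let $m\geq1$ be such that every root of unity which is a quotient of two elements of $\Delta(f)$ is an $m$-th root of unity. There is a finite set $S\subset\Qb$ with the following property: for all $n\geq 1$ and all $\alpha_1,\ldots,\alpha_n\in\Qb\setminus S$ with distinct $m$-th powers, the numbers
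$$
f(\alpha_1),\ldots,f(\alpha_n)
$$
are algebraically independent over $\bF$, and in particular over $\Qb$.

One can take for $S$ the set consisting of $0$ and of the common zeros of the solutions of a suitable right factor of $L_f$ of positive order. If $L_f$ is irreducible, one can take $S=\{0\}\cup\{\alpha\in\Qb: f(\alpha)=0\}$.
\end{thm}

\begin{remark}
1. None of the restrictions can be dropped. The values of an exponential polynomial at $1,2,3,\ldots$ lie in a field of finite transcendence degree. An $E$-function can vanish on any given finite subset of $\Qb$, and it can be invariant under any given finite group of rotations.

2. For $J_0$, we have $\Delta(J_0)=\{\pm2i\}$, and $L_{J_0}$ is irreducible with no singular point in $\CC^\times$. So $m=2$ and $S=\{0\}$, which is Theorem~\ref{thm:siegel}.

3. Distinct positive numbers have distinct $m$-th powers. Thus the values of $f$ at all positive algebraic numbers, with finitely many exceptions, are algebraically independent.
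\end{remark}

For several functions we prove two results. The first says that, away from finitely many ratios, there are no relations linking values at different points. It is a counterpart for $E$-functions of the purity theorems of Adamczewski and Faverjon for Mahler functions \cite{AFMahler}.

\begin{thm}[Proved in Section~\ref{sec:purity}]\label{thm:purity}
For $1\leq i\leq n$, let $\cF_i$ be a finite set of $E$-functions, let $\Delta_i=\bigcup_{f\in\cF_i}\Delta(f)$ and let $\alpha_i\in\Qb^\times$. If the sets $\alpha_i\Delta_i$ are pairwise disjoint, then the fields
$$
\bF\big(f^{(l)}(\alpha_i): f\in\cF_i,\ l\geq0\big),\qquad 1\leq i\leq n,
$$
are linearly disjoint over $\bF$. In particular, if $f_i\in\cF_i$ and no $f_i(\alpha_i)$ lies in $\bP$, then $f_1(\alpha_1),\ldots,f_n(\alpha_n)$ are algebraically independent over $\bF$.
\end{thm}

For instance, if neither $f$ nor $g$ is an exponential polynomial, then the pairs $(\alpha,\beta)\in\Qb^2$ for which $f(\alpha)$ and $g(\beta)$ are algebraically dependent lie on finitely many lines.

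The second result puts no condition on the ratios. It is a Siegel--Shidlovskii theorem for infinitely many points at once, with a single finite exceptional set. The case $\Gamma=\Qb^\times$ concerns the values at all algebraic points.

\begin{thm}[Proved in Section~\ref{sec:uniform}]\label{thm:uniform}
Let $f_1,\ldots,f_r$ be $E$-functions and let $\Gamma$ be a subgroup of $\Qb^\times$. The following are equivalent.
\begin{enumerate}
\item The functions $f_j(\gamma x)$, for $1\leq j\leq r$ and $\gamma\in\Gamma$, are algebraically independent over the field generated by the exponential polynomials.
\item There is a finite set $S$ such that, for every $\alpha\in\Qb^\times$, the numbers $f_j(\beta)$, for $1\leq j\leq r$ and $\beta\in\alpha\Gamma\setminus S$, are algebraically independent over $\bF$.
\end{enumerate}
\end{thm}

Theorem~\ref{thm:main} takes a sharp form for the hypergeometric series
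$$
F(z)={}_pF_q[a_1,\ldots,a_p;b_1,\ldots,b_q;z]=\sum_{n\geq0}\frac{(a_1)_n\cdots(a_p)_n}{(b_1)_n\cdots(b_q)_n}\frac{z^n}{n!}
$$
with $p\leq q$, $a_i\in\QQ$ and $b_j\in\QQ\setminus\ZZ_{\leq0}$. With $d=q+1-p$, the series $F(x^d)$ is an $E$-function \cite{Shid}. No further condition on the parameters is needed.

\begin{thm}[Proved in Section~\ref{sec:hyper}]\label{thm:hyper}
Let $z_1,\ldots,z_n$ be distinct nonzero algebraic numbers. If $d$ is odd, assume also that $z_i\neq-z_j$ for all $i,j$. Then $F(z_1),\ldots,F(z_n)$ are algebraically independent over $\bF$, unless one of them lies in $\bP$.

If $F(x^d)$ is not an exponential polynomial, then $F(z)\in\bP$ for only finitely many $z\in\Qb^\times$. If moreover no $a_i$ and no $a_i-b_j$ is an integer, there is no such $z$.
\end{thm}

Delaygue \cite{Delaygue} proved that the transcendental values of $F$ at algebraic points are linearly independent. The sign condition in Theorem~\ref{thm:hyper} cannot be omitted, because of Kummer's identity ${}_1F_1[a;2a;z]=e^z\,{}_1F_1[a;2a;-z]$.

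The method is as follows. For each $\omega\in\Qb^\times$ we consider the elements of weight $\omega$, for an exponential torus at infinity, in the Lie algebra of the differential Galois group of all $E$-functions. They induce derivations of the ring of \emph{values}. These derivations kill $f(\alpha)$ unless $\omega\in\alpha\Delta(f)$, so an ordering of the points makes a Jacobian matrix triangular. The derivations are algebraic versions of the alien derivations of \'Ecalle \cite{Ecalle}, who used them to prove the independence of resurgent functions. Their relation to the exponential torus is due to Martinet and Ramis \cite{MR}. The passage from functions to values rests on a theorem of Beukers. Fischler and Rivoal \cite{FR} recently used that theorem in a similar way, to transfer asymptotic decompositions from $E$-functions to their values.

Section~\ref{sec:not} fixes the notation and states the two results on $E$-functions that we use. The derivations are constructed in Section~\ref{sec:der} and transferred to values in Section~\ref{sec:val}. Sections~\ref{sec:one} and~\ref{sec:several} treat one and several functions. Section~\ref{sec:app} contains the applications, to hypergeometric series and to the $E$-function built on Ap\'ery's numbers.

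\section{Notations and conventions}\label{sec:not}

Our reference for differential Galois theory is \cite{vdPS}. We use the following notation.
\begin{itemize}
\item $k=\Qb(x)$ and $\delta=x\,d/dx$. An \emph{operator} is an element of $k[\delta]$.
\item $\cE$ is the ring of $E$-functions. It is stable under $d/dx$ and under $x\mapsto\alpha x$ for $\alpha\in\Qb$. The ring $\bE=\{f(1):f\in\cE\}$ therefore contains all values of $E$-functions at algebraic points.
\item $\cP\subset\cE[1/x]$ is the ring of exponential polynomials.
\item $\cL=\Qb[x^a\ (a\in\QQ),\log x]$. The ring generated by $\cL$ and $\cE$ is $R$, the ring generated by $\cL$ and $\cP$ is $\cL\cP$, and $\fK=\Frac R$.
\item $\widehat\cL=\Qb((1/x))[x^a\ (a\in\QQ),\log x]$ and $\widehat R=\bigoplus_{\rho\in\Qb}e^{\rho x}\widehat\cL$.
\end{itemize}
The elements of $R$ are holomorphic on the Riemann surface of the logarithm. Each has a unique finite expansion
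\begin{equation}\label{eq:exp}
g=\sum_{a\in\QQ\cap[0,1),\ j\geq0}g_{a,j}\,x^a(\log x)^j,\qquad g_{a,j}\in\cE[1/x].
\end{equation}
Thus $R=\cE[1/x]\otimes_{\Qb[x,1/x]}\cL$. The rings $R$ and $\widehat R$ are domains, and their fraction fields have field of constants $\Qb$. Indeed, they embed in the universal Picard--Vessiot rings of $\Qb((x))$ and $\Qb((1/x))$ \cite[Section 3.2]{vdPS}.

\begin{thm}[Andr\'e {\cite[Th\'eor\`emes 4.2 and 4.3]{Andre}}]\label{thm:andre}
Every $E$-function is annihilated by a nonzero operator that has a basis of solutions in $R$ and a basis of solutions in $\widehat R$.
\end{thm}

\begin{thm}[Beukers {\cite[Proposition 4.1]{Beukers}}]\label{thm:beukers}
If $f\in\cE$ and $f(1)=0$, then $f/(x-1)\in\cE$.
\end{thm}

\subsection*{The Galois group}
The ring $\cE$ is countable. So $\fK$ is the union of a sequence $K_1\subset K_2\subset\cdots$ of Picard--Vessiot extensions of $k$, each generated by a root of $x$, by $\log x$, and by the solutions of finitely many operators as in Theorem~\ref{thm:andre}. Let $\cG$ be the group of differential automorphisms of $\fK$ over $k$. It maps onto the Galois group of each $K_i$. It preserves $\cL$ and $R$, and the orbit of each element of $R$ spans a finite-dimensional $\Qb$-vector space.

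A \emph{solution space} is a finite-dimensional $\cG$-stable $\Qb$-subspace $V\subset R$. Equivalently, $V\subset R$ is the space spanned by a full basis of solutions of a monic operator, which is unique and is denoted by $L_V$. The differential field $k\langle V\rangle$ is a Picard--Vessiot extension of $k$, and $\cG$ maps onto its Galois group. For $g\in R$, the span $V_g$ of $\cG g$ is the solution space of the minimal operator of $g$.

Let $\cN\subset\cG$ be the subgroup fixing $\cL$ pointwise. By \eqref{eq:exp}, the restriction to $\cL$ of any $\sigma\in\cG$ extends to some $\eta\in\cG$ that fixes $\cE$ pointwise. Then $\sigma\eta^{-1}\in\cN$, and hence
\begin{equation}\label{eq:N}
V_f\text{ is spanned by }\cN f\qquad\text{for all }f\in\cE .
\end{equation}

\subsection*{Dilations and common zeros}
Let $\alpha\in\Qb^\times$ and $c\in\Qb$, and choose a complex logarithm $\lambda$ of $\alpha$. The formulas
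$$
f(x)\mapsto f(\alpha x)\quad(f\in\cE),\qquad x^a\mapsto e^{a\lambda}x^a,\qquad \log x\mapsto\log x+c
$$
define a $\Qb$-algebra automorphism $s$ of $R$ that commutes with $\delta$. We call it a \emph{dilation of ratio $\alpha$ and shift $c$}. It normalizes $\cG$. If $V$ is a solution space, then so is $sV$, and $L_{sV}$ is obtained from $L_V$ by the substitution $x\mapsto\alpha x$.

For a solution space $V$, let $Z(V)$ be the set of points of $\CC^\times$ at which all local solutions of $L_V$ vanish. These solutions are holomorphic, being $\CC$-linear combinations of elements of $V$. We have
$$
Z(0)=\CC^\times,\qquad Z(V+V')=Z(V)\cap Z(V'),\qquad Z(sV)=\alpha^{-1}Z(V).
$$
If $V\neq0$, the points of $Z(V)$ are singular points of $L_V$, so $Z(V)$ is a finite subset of $\Qb^\times$.

\section{Derivations attached to the point at infinity}\label{sec:der}

By Theorem~\ref{thm:andre} and the uniqueness of Picard--Vessiot extensions, each $K_i$ embeds in $\Frac\widehat R$. Automorphisms of $K_i$ extend to $K_{i+1}$, so these embeddings can be chosen compatibly. Hence there are differential $k$-embeddings $\iota:\fK\to\Frac\widehat R$. Any such $\iota$ maps $R$ into $\widehat R$, as one sees on generators. Put
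$$
R_\rho=\{g\in R:\iota(g)\in e^{\rho x}\widehat\cL\}.
$$
If $V$ is a solution space, then $\iota(V)$ is the space of all solutions of $L_V$ in $\widehat R$, and $L_V$ preserves each $e^{\rho x}\widehat\cL$. Therefore
$$
V=\bigoplus_\rho\,(V\cap R_\rho)\qquad\text{and}\qquad R=\bigoplus_\rho R_\rho .
$$
This is a grading of the ring $R$ by $\delta$-stable subspaces, with $\cL\subset R_0$ and $e^{\rho x}\in R_\rho$. We call it the \emph{exponential grading} defined by $\iota$.

The dimension of $V\cap R_\rho$ does not depend on $\iota$. When it is nonzero, we say that $\rho$ is an exponent of $V$ with this multiplicity. We write $\Exp(V)$ for the set of exponents and $\Delta(V)$ for the set of their nonzero differences. For $f\in\cE$ we have $\Delta(V_f)=\Delta(f)$.

\begin{defin}
For $\omega\in\Qb^\times$, let $\cD_\omega$ be the set of derivations $D$ of $R$ that vanish on $\Qb[x]$, commute with $\delta$, and satisfy
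$$
D(R_\rho)\subset R_{\rho+\omega}\quad\text{for all }\rho
$$
for at least one exponential grading. Let $\cD=\bigcup_{\omega\in\Qb^\times}\cD_\omega$.
\end{defin}

We extend these derivations to $\fK$. They commute with all operators.

\begin{lem}\label{lem:basic}
Let $D\in\cD_\omega$ and let $V$ be a solution space.
\begin{enumerate}
\item $D$ preserves $V$ and is nilpotent on $V$. It is zero on $V$ unless $\omega\in\Delta(V)$. In particular, $D$ is zero on $\cL\cP$.
\item If $\sigma\in\cG$, then $\sigma D\sigma^{-1}\in\cD_\omega$.
\item If $s$ is a dilation of ratio $\alpha$, then $sDs^{-1}\in\cD_{\alpha\omega}$ and $\Exp(sV)=\alpha\Exp(V)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Since $D$ commutes with $L_V$, it preserves $V$. It shifts a finite grading of $V$ by $\omega\neq0$, which gives the next two claims. Each of $x^a$, $\log x$ and $e^{\rho x}$ lies in a solution space with a single exponent.

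(2) If $\iota$ defines the grading $(R_\rho)$, then $\iota\sigma^{-1}$ defines the grading $(\sigma R_\rho)$.

(3) The formulas defining $s$, together with $e^{\rho x}\mapsto e^{\alpha\rho x}$, define an automorphism $\hat s$ of $\widehat R$ that commutes with $\delta$. The map $\hat s\iota s^{-1}$ is a differential $k$-embedding. The part of degree $\alpha\rho$ of its grading is $sR_\rho$. Both claims follow.
\end{proof}

The next lemma produces elements of $\cD$. Recall that the Lie algebra of the Galois group of a Picard--Vessiot extension $K/k$ consists of the $k$-linear derivations of $K$ that commute with $\delta$ \cite[Theorem 1.27]{vdPS}.

\begin{lem}\label{lem:lift}
Fix an exponential grading. Let $V$ be a solution space and let $\fg\subset\End(V)$ be the Lie algebra of the Galois group of $K=k\langle V\rangle$. Then $\fg=\bigoplus_{\omega\in\Qb}\fg_\omega$, where $\fg_\omega$ consists of the elements of $\fg$ that shift the grading of $V$ by $\omega$. For $\omega\neq0$, every element of $\fg_\omega$ is the restriction of an element of $\cD_\omega$.
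\end{lem}

\begin{proof}
Let $T=\Hom((\Qb,+),\Qb^\times)$. Letting $t\in T$ act on $R_\rho$ by the scalar $t(\rho)$, we obtain a subgroup of $\cG$. It acts by conjugation on $\End(V)$ and preserves $\fg$. An endomorphism that shifts the grading by $\omega$ is multiplied by $t(\omega)$, and the characters $t\mapsto t(\omega)$ are distinct for distinct $\omega$. This gives the decomposition.

If $K\subset K'$ are two such fields, the restriction map between the Galois groups is surjective. In characteristic zero, so is the restriction map $\fg'\to\fg$. It is $T$-equivariant, and therefore maps $\fg'_\omega$ onto $\fg_\omega$. Extending step by step along the sequence $(K_i)$, we extend any element of $\fg_\omega$ to a $k$-linear derivation $D$ of $\fK$ that commutes with $\delta$ and satisfies $tDt^{-1}=t(\omega)D$ for all $t\in T$. This $D$ preserves all solution spaces, hence $R$, and it maps $R_\rho$ into $R_{\rho+\omega}$.
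\end{proof}

\begin{prop}\label{prop:kernel}
An element $g\in R$ is killed by $\cD$ if and only if $g\in\cL\cP$. In particular, an $E$-function is killed by $\cD$ if and only if it is an exponential polynomial.
\end{prop}

\begin{proof}
One implication is in Lemma~\ref{lem:basic}(1). Suppose that $\cD$ kills $g$. By Lemma~\ref{lem:basic}(2), it kills $V=V_g$. Let $G$ be the Galois group of $k\langle V\rangle$ and fix an exponential grading. Lemma~\ref{lem:lift} gives $\fg=\fg_0$, so the identity component $G^0$ preserves each $V_\rho=V\cap R_\rho$.

The fixed field of $G^0$ is finite over $k$ and consists of functions meromorphic on the Riemann surface of the logarithm. It is therefore contained in $k(x^{1/l})$ for some $l$. It follows that $V_\rho$, and hence also $e^{-\rho x}V_\rho$, is the space of solutions of a linear differential equation over $k(x^{1/l})$. Now $e^{-\rho x}V_\rho\subset R_0$, and $\iota$ multiplies $x^{1/l}$ by a root of unity. So the equation of $e^{-\rho x}V_\rho$ has a basis of solutions in $\widehat\cL$, and it is regular singular at infinity.

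Consequently, each $u\in e^{-\rho x}V_\rho$ has at most polynomial growth at infinity in sectors of bounded opening. The coefficients $u_{a,j}$ in \eqref{eq:exp} are linear combinations, with coefficients in $\CC\otimes\cL$, of finitely many of the functions $u(e^{2\pi i n}x)$, $n\in\ZZ$. They have polynomial growth too, so they are Laurent polynomials by Liouville's theorem. Thus $V_\rho\subset e^{\rho x}\cL$ and $g\in\cL\cP$.

The last assertion follows from the uniqueness of \eqref{eq:exp}.
\end{proof}

The following Jacobian criterion is needed only for Theorem~\ref{thm:uniform}.

\begin{lem}\label{lem:jac}
Let $g_1,\ldots,g_n\in R$ be algebraically independent over $\Frac(\cL\cP)$. If $c_1,\ldots,c_n\in\fK$ satisfy $\sum c_iDg_i=0$ for all $D\in\cD$, then all the $c_i$ are zero.
\end{lem}

\begin{proof}
Choose a solution space $V$ such that $K=k\langle V\rangle$ contains the $g_i$ and the $c_i$. Let $G$ be the Galois group of $K$, and let $Y$ be the wronskian matrix of a basis of $V$. Let $\fp\subset\fg$ be the $\Qb$-span of the restrictions to $K$ of the elements of $\cD$. By Lemma~\ref{lem:basic}, $\fp$ is $G$-stable, hence an ideal, and it is spanned by nilpotent elements. It is therefore the Lie algebra of a connected closed normal subgroup $P$ of $G$ \cite[Section 7]{Borel}.

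We claim that $K^P\subset\Frac(\cL\cP)$. The field $K^P$ is a Picard--Vessiot extension of $k$, so it is generated by elements of $k[Y,1/\det Y]$ \cite[Corollaries 1.38 and 1.40]{vdPS}. Write such an element as $g/(h\det(Y)^l)$ with $g\in R$ and $h\in\Qb[x]$. Each $D\in\cD$ has trace zero on $V$ and so kills $\det Y$. It then kills $g$ as well. Proposition~\ref{prop:kernel} proves the claim.

The elements of $\fp$ act on $Y$ by right multiplication by constant matrices. Hence a $\Qb$-basis of $\fp$ is linearly independent over $K$. Since $\dim\fp$ is the transcendence degree of $K/K^P$, every derivation of $K/K^P$ is a $K$-linear combination of elements of $\fp$. By the claim, for each $i$ one such derivation sends $g_i$ to $1$ and the other $g_j$ to $0$. So $c_i=0$.
\end{proof}

\section{From functions to values}\label{sec:val}

Let $\ev:R\to\bE$ be the evaluation at $x=1$ on the principal branch, so that $\ev(x^a)=1$ and $\ev(\log x)=0$. It is a surjective ring morphism. For a solution space $V$, we have $\ev(V)=0$ if and only if $1\in Z(V)$.

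\begin{lem}\label{lem:ev}
\begin{enumerate}
\item The kernel of $\ev$ is stable under $\cN$ and under $\cD$.
\item Each $D\in\cD$ induces a derivation $\overline D$ of $\bE$ with $\overline D\circ\ev=\ev\circ D$. Its extension to $\Frac\bE$ is zero on $\bF$.
\item A nonzero element of $\cE[1/x]$ has finitely many zeros in $\Qb^\times$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\mathfrak m$ be the ideal of $R$ generated by $\log x$ and the $x^a-1$. It is contained in $\ker\ev$. Any $g\in R$ is congruent modulo $\mathfrak m$ to an $E$-function $h$. If $\ev(g)=0$, then $h(1)=0$, and $h\in(x-1)\cE\subset\mathfrak m$ by Theorem~\ref{thm:beukers}. Thus $\ker\ev=\mathfrak m$. The generators of $\mathfrak m$ are fixed by $\cN$ and killed by $\cD$, which proves (1). Assertion (2) follows, since $\cD$ kills $\cP$.

Assertion (3) is well known. If $h\in\cE$ vanishes at $1$, then $\ev(V_h)=0$ by (1) and \eqref{eq:N}. Applying dilations, we see that every zero of $h$ in $\Qb^\times$ lies in the finite set $Z(V_h)$.
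\end{proof}

\begin{defin}
For $\xi\in\Frac\bE$, let
$$
\Phi(\xi)=\{\omega\in\Qb^\times:\overline D\xi\neq0\text{ for some }D\in\cD_\omega\}.
$$
For $f\in\cE$ and $\omega\in\Qb^\times$, let $U_\omega(f)$ be the span of the $Dv$ with $D\in\cD_\omega$ and $v\in V_f$. Let $\Phi(f)=\{\omega:U_\omega(f)\neq0\}$.
\end{defin}

By Lemma~\ref{lem:basic}, $U_\omega(f)$ is a solution space contained in $V_f$, and $\Phi(f)\subset\Delta(f)$. For a dilation $s$ of ratio $\alpha$, the same lemma gives
\begin{equation}\label{eq:equiv}
sU_\omega(f)=U_{\alpha\omega}(sf).
\end{equation}
In characteristic zero, a derivation that vanishes on a subfield vanishes on every element algebraic over it. Hence, for $\xi,\xi_1,\ldots,\xi_n\in\bE$,
\begin{equation}\label{eq:alg}
\xi\text{ algebraic over }\bF(\xi_1,\ldots,\xi_n)\ \Longrightarrow\ \Phi(\xi)\subset\bigcup_i\Phi(\xi_i).
\end{equation}

The sets $\Phi$ of all the values of $f$ are determined by finitely many right factors of $L_f$.

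\begin{prop}\label{prop:key}
Let $f\in\cE$ and $\alpha,\omega\in\Qb^\times$. Then
$$
\alpha\omega\in\Phi(f(\alpha))\iff\alpha\notin Z(U_\omega(f)).
$$
In particular, $\Phi(f(\alpha))\subset\alpha\Phi(f)$, with equality for all but finitely many $\alpha$.
\end{prop}

\begin{proof}
By \eqref{eq:equiv}, replacing $f$ by $f(\alpha x)$ and $\omega$ by $\alpha\omega$ reduces us to $\alpha=1$. If $1\in Z(U_\omega(f))$, then $\ev(Df)=0$ for all $D\in\cD_\omega$, that is, $\omega\notin\Phi(f(1))$.

Conversely, suppose that $\ev(Df)=0$ for all $D\in\cD_\omega$. For $\nu\in\cN$ we have
$$
D\nu f=\nu\big((\nu^{-1}D\nu)f\big),
$$
and this lies in $\ker\ev$ by Lemmas~\ref{lem:basic}(2) and~\ref{lem:ev}(1). By \eqref{eq:N}, $\ev$ vanishes on $U_\omega(f)$.
\end{proof}

\begin{prop}\label{prop:const}
\begin{enumerate}
\item If $\xi\in\bE$ and $\Phi(\xi)=\emptyset$, then $\xi\in\bP$.
\item If $\xi\in\Frac\bE$ and $\Phi(\xi)=\emptyset$, then $\xi\in\bF$.
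\end{enumerate}
\end{prop}

\begin{proof}
(1) Write $\xi=f(1)$ with $f\in\cE$ and put $U=\sum_\omega U_\omega(f)$. By Proposition~\ref{prop:key}, $1\in Z(U)$. So $L_U$ has a basis of solutions holomorphic at $1$, with orders of vanishing $1\leq e_1<\cdots<e_r$ (possibly $r=0$). By Fuchs' theorem, up to a left factor in $k^\times$,
$$
L_U=\prod_{i=1}^r(\theta-e_i)+(x-1)M,\qquad\theta=(x-1)\frac d{dx},
$$
where $M$ is a polynomial in $\theta$ whose coefficients are rational functions regular at $1$. Note that $\prod e_i\neq0$. Multiplying by a suitable polynomial that does not vanish at $1$, we obtain $L\in\Qb[x][d/dx]$ that kills $U$ and satisfies $(Lg)(1)=g(1)$ for every $g$ holomorphic at $1$.

The $E$-function $h=Lf$ has $h(1)=\xi$, and $Dh=L(Df)=0$ for all $D\in\cD$. By Proposition~\ref{prop:kernel}, $h$ is an exponential polynomial. So $\xi\in\bP$.

(2) The set $I=\{v\in R:\xi\ev(v)\in\bE\}$ is an ideal of $R$. It is stable under $\cD$ because $\xi\ev(Dv)=\overline D(\xi\ev(v))$. It contains some $u$ with $\ev(u)\neq0$. Let $u_1,\ldots,u_r$ be a basis of the $\cD$-stable space $W=I\cap V_u$. These functions are linearly independent over $\CC$, since their wronskian is nonzero. Let $e_1<\cdots<e_r$ be the orders of vanishing at $1$ of the nonzero elements of their $\CC$-span. We have $e_1=0$ because $u\in W$.

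Put $w=\det\big(u_j^{(e_i)}\big)$. Then $\ev(w)\neq0$, and $w\in I$ by expansion along the first row. Each $D\in\cD$ is nilpotent on $W$, so $Dw=\operatorname{tr}(D|_W)\,w=0$. Proposition~\ref{prop:kernel} gives $\ev(w)\in\bP$. Finally, $\xi\ev(w)$ lies in $\bE$ and is killed by all the $\overline D$. By (1), it lies in $\bP$.
\end{proof}

\section{The case of one function}\label{sec:one}

Let $\mu_\infty$ be the group of roots of unity, and write $[\omega]$ for the class of $\omega$ in $\Qb^\times/\mu_\infty$. This abelian group is torsion-free, so it has total orders compatible with multiplication. Given such an order and an $E$-function $f$ with $\Phi(f)\neq\emptyset$, let $\Phi^+$ be the set of elements of $\Phi(f)$ whose class is the largest, and put
$$
U^+=\sum_{\omega\in\Phi^+}U_\omega(f).
$$
This is a nonzero solution space contained in $V_f$.

\begin{prop}\label{prop:order}
Let $\alpha_1,\ldots,\alpha_n\in\Qb^\times\setminus Z(U^+)$. Assume that, for $i\neq j$, the ratio $\alpha_i/\alpha_j$ is not a quotient of two elements of $\Phi^+$. Then $f(\alpha_1),\ldots,f(\alpha_n)$ are algebraically independent over $\bF$.
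\end{prop}

\begin{proof}
Number the points so that $[\alpha_1]\leq\cdots\leq[\alpha_n]$, and fix $i$. Since $\alpha_i\notin Z(U^+)$, there is $\omega\in\Phi^+$ with $\alpha_i\notin Z(U_\omega(f))$. By Proposition~\ref{prop:key}, $\alpha_i\omega\in\Phi(f(\alpha_i))$.

Suppose that $\alpha_i\omega\in\Phi(f(\alpha_j))$ for some $j<i$. The same proposition gives $\alpha_i\omega=\alpha_j\omega'$ with $\omega'\in\Phi(f)$. As $[\alpha_j]\leq[\alpha_i]$ and $[\omega']\leq[\omega]$, both inequalities are equalities. So $\omega'\in\Phi^+$ and $\alpha_i/\alpha_j=\omega'/\omega$, contrary to the assumption.

By \eqref{eq:alg}, $f(\alpha_i)$ is transcendental over $\bF(f(\alpha_1),\ldots,f(\alpha_{i-1}))$. This holds for every $i$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Since $f$ is not an exponential polynomial, Proposition~\ref{prop:kernel} shows that $\Phi(f)\neq\emptyset$. Choose any order as above and put $S=\{0\}\cup Z(U^+)$. This set is finite, and $L_{U^+}$ is a right factor of $L_f$ of positive order.

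A quotient of two elements of $\Phi^+$ is a root of unity, and $\Phi^+\subset\Delta(f)$. So it is an $m$-th root of unity, and Proposition~\ref{prop:order} applies to points outside $S$ with distinct $m$-th powers.

If $L_f$ is irreducible, then $U^+=V_f$, and $Z(U^+)$ consists of algebraic zeros of $f$. There are finitely many of these by Lemma~\ref{lem:ev}(3).
\end{proof}

\section{The case of several functions}\label{sec:several}

\subsection{When the sets $\alpha_i\Delta_i$ are disjoint}\label{sec:purity}

\begin{proof}[Proof of Theorem~\ref{thm:purity}]
Replacing each $f\in\cF_i$ by $f(\alpha_ix)$, we may assume by Lemma~\ref{lem:basic}(3) that all the $\alpha_i$ equal $1$. Let $F_i$ be the field generated over $\bF$ by the numbers $\ev(\delta^lv)$, for $l\geq0$, $v\in V_f$ and $f\in\cF_i$. It contains the $i$-th field of the statement. By Lemma~\ref{lem:basic}(1), $F_i$ is stable under every $\overline D$, and it is killed by $\overline D$ when $D\in\cD_\omega$ with $\omega\notin\Delta_i$.

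Let $\cD'=\bigcup_{\omega\in\Delta_1}\cD_\omega$, and let $C$ be the subfield of $\Frac\bE$ killed by $\overline D$ for all $D\in\cD'$. It contains $F_2,\ldots,F_n$. An element of $F_1\cap C$ is killed by every $\overline D$, so $F_1\cap C=\bF$ by Proposition~\ref{prop:const}(2).

We claim that $F_1$ and $C$ are linearly disjoint over $\bF$. Otherwise there is a relation $\sum_{j=1}^l\xi_j\eta_j=0$ in which the $\eta_j\in C$ are linearly independent over $\bF$ and the $\xi_j\in F_1$ are not all zero. Take $l$ minimal and $\xi_1=1$. Applying $\overline D$ with $D\in\cD'$ gives a shorter relation, so $\overline D\xi_j=0$ for all $j$. Hence $\xi_j\in F_1\cap C=\bF$, a contradiction. Induction on $n$ proves the first assertion.

By Proposition~\ref{prop:const}(1) and \eqref{eq:alg}, an element of $\bE\setminus\bP$ is transcendental over $\bF$. The second assertion follows.
\end{proof}

\subsection{When the points are arbitrary}\label{sec:uniform}

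Say that a family $(\xi_i)$ of elements of $\bE$ is \emph{$\cD$-free} if there is no nonzero, finitely supported family $(c_i)$ in $\Frac\bE$ such that $\sum c_i\overline D\xi_i=0$ for all $D\in\cD$. A $\cD$-free family is algebraically independent over $\bF$. Indeed, if $A(\xi)=0$ were a relation over $\bF$ of minimal degree, one could take $c_i=(\partial A/\partial X_i)(\xi)$.

\begin{lem}\label{lem:zeros}
Let $u\in R$ be nonzero. There are $c\in\Qb$ and a finite set $Z$ such that $\ev(su)\neq0$ for every dilation $s$ of shift $c$ whose ratio is not in $Z$.
\end{lem}

\begin{proof}
Choose $c$ such that substituting $c$ for $\log x$ in $u$ gives a nonzero element $u_c$, which lies in $\cE[x^{\pm1/l}]$ for some $l$. The product $h$ of the conjugates of $u_c$ under $x^{1/l}\mapsto\zeta x^{1/l}$, $\zeta^l=1$, is a nonzero element of $\cE[1/x]$. If $s$ has ratio $\alpha$ and shift $c$, then $\ev(su)$ is one of the values of the multivalued function $u_c$ at $\alpha$. So $\ev(su)=0$ implies $h(\alpha)=0$, and Lemma~\ref{lem:ev}(3) applies.
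\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:uniform}]
Suppose that (1) fails, and take a nontrivial relation with coefficients in $\cP$. By Lemma~\ref{lem:ev}(3), it specializes to a nontrivial relation over $\bF$ among finitely many numbers $f_j(\alpha\gamma)$, for all but finitely many $\alpha\in\Qb^\times$. So (2) fails.

Now assume (1). By the uniqueness of \eqref{eq:exp}, the functions $f_j(\gamma x)$ are algebraically independent over $\Frac(\cL\cP)$. We show that the families in (2) are $\cD$-free for a suitable $S$.

\smallskip
\emph{Step 1: reduction to a free abelian group of finite rank.}
Let $\Delta=\bigcup_j\Delta(f_j)$. Let $\Gamma_0$ be the group generated by those quotients of two elements of $\Delta$ that lie in $\Gamma$. If $\beta,\beta'\in\alpha\Gamma$ lie in different cosets of $\Gamma_0$, then $\beta\Delta\cap\beta'\Delta=\emptyset$. By Proposition~\ref{prop:key}, for a given $D\in\cD$, the points $\beta\in\alpha\Gamma$ with some $\overline D(f_j(\beta))\neq0$ lie in a single coset of $\Gamma_0$. A relation of the kind excluded by $\cD$-freeness therefore splits into one such relation for each coset, and we may assume that $\Gamma=\Gamma_0$.

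Write $\Gamma_0=\mu\times\Gamma_1$, with $\mu$ finite and $\Gamma_1$ free abelian of finite rank. Let $g_1,\ldots,g_n$ be the functions $f_j(\zeta x)$, for $1\leq j\leq r$ and $\zeta\in\mu$. It suffices to find a finite set $Z$ such that, for every $\alpha\in\Qb^\times$, the family
\begin{equation}\label{eq:family}
g_j(\alpha\beta)\qquad(1\leq j\leq n,\ \beta\in\Gamma_1,\ \alpha\beta\notin Z)
\end{equation}
is $\cD$-free. One then takes $S=\mu Z$.

\smallskip
\emph{Step 2: a Jacobian matrix over a skew group ring.}
Choosing logarithms of a basis of $\Gamma_1$, we obtain dilations $s_\gamma$ of ratio $\gamma\in\Gamma_1$ and shift $0$, with $s_\beta s_\gamma=s_{\beta\gamma}$. Let $\Lambda=\bigoplus_{\gamma\in\Gamma_1}\fK\,t_\gamma$ be the ring defined by
$$
t_\beta t_\gamma=t_{\beta\gamma},\qquad t_\gamma a=s_\gamma(a)t_\gamma\quad(a\in\fK),
$$
and let $\Lambda_R$ be the subring of elements with coefficients in $R$. As an iterated skew Laurent polynomial ring over a field, $\Lambda$ is a left and right Noetherian domain. It therefore has a skew field of fractions $\mathcal Q$, on both sides \cite[Chapters 1 and 2]{McR}.

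For $D\in\cD_\omega$, put $D_\gamma=s_\gamma Ds_\gamma^{-1}\in\cD_{\gamma\omega}$. We have $D_\gamma g_j=0$ unless $\gamma\omega\in\Delta(g_j)$. So the sum
$$
J_{j,D}=\sum_{\gamma\in\Gamma_1}(D_\gamma g_j)\,t_\gamma
$$
is finite and lies in $\Lambda_R$. Since $s_\beta D_\gamma=D_{\beta\gamma}s_\beta$, for elements $c_j=\sum_\beta c_{j,\beta}t_\beta$ of $\Lambda$ we have
\begin{equation}\label{eq:product}
\sum_jc_jJ_{j,D}=\sum_{\eta\in\Gamma_1}\Big(\sum_{j,\beta}c_{j,\beta}\,D_\eta(s_\beta g_j)\Big)t_\eta .
\end{equation}
If this vanishes for all $D\in\cD$, then the coefficient of $t_1$ and Lemma~\ref{lem:jac} show that all the $c_j$ are zero. The $n$ rows of the matrix $(J_{j,D})$ are thus left linearly independent over $\Lambda$, and hence over $\mathcal Q$. So some $n$ of its columns form a matrix $J$ that is invertible over $\mathcal Q$.

Taking a common right denominator for the entries of $J^{-1}$, we get a matrix $Q$ over $\Lambda$ and a nonzero $q\in\Lambda$ with
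\begin{equation}\label{eq:JQ}
JQ=qI_n .
\end{equation}
After right multiplication by a suitable nonzero element of $R$, we may assume that $q$ and the entries of $Q$ lie in $\Lambda_R$. Fix a total order on the group $\Gamma_1$, and let $u\,t_\tau$ be the highest term of $q$. Let $c$ and $Z$ be given by Lemma~\ref{lem:zeros} for $u$.

\smallskip
\emph{Step 3: specialization.}
Let $s$ be a dilation of ratio $\alpha$ and shift $c$. The space $M=\bigoplus_{\beta\in\Gamma_1}(\Frac\bE)\,t_\beta$ is a right $\Lambda_R$-module for the action
$$
(\xi t_\beta)\cdot(at_\gamma)=\xi\,\ev(ss_\beta a)\,t_{\beta\gamma}.
$$
Suppose that $\sum c_{j,\beta}\overline D(g_j(\alpha\beta))=0$ for all $D\in\cD$, where the finitely many nonzero $c_{j,\beta}\in\Frac\bE$ all have $\alpha\beta\notin Z$. Put $c_j=\sum_\beta c_{j,\beta}t_\beta\in M$. As in \eqref{eq:product}, the coefficient of $t_\eta$ in $\sum_jc_j\cdot J_{j,D}$ is
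$$
\sum_{j,\beta}c_{j,\beta}\ev(sD_\eta s_\beta g_j)=\sum_{j,\beta}c_{j,\beta}\,\overline{sD_\eta s^{-1}}\big(g_j(\alpha\beta)\big).
$$
It is zero because $sD_\eta s^{-1}\in\cD$. Hence $(c_1,\ldots,c_n)\cdot J=0$, and \eqref{eq:JQ} gives $c_j\cdot q=0$ for every $j$.

If $c_j\neq0$, let $c_{j,\beta}t_\beta$ be its highest term. The coefficient of $t_{\beta\tau}$ in $c_j\cdot q$ is $c_{j,\beta}\ev(ss_\beta u)$. It is nonzero, because $ss_\beta$ is a dilation of shift $c$ and of ratio $\alpha\beta\notin Z$. This is a contradiction. So all the $c_j$ are zero, and the family \eqref{eq:family} is $\cD$-free.
\end{proof}

\section{Applications}\label{sec:app}

\subsection{Generalized hypergeometric series}\label{sec:hyper}

We keep the notation of Theorem~\ref{thm:hyper}. Put $f(x)=F(x^d)$ and let $\mu_d$ be the group of $d$-th roots of unity. The series $F$ is annihilated by
$$
H=\delta_z\prod_{j=1}^q(\delta_z+b_j-1)-z\prod_{i=1}^p(\delta_z+a_i),\qquad\delta_z=z\frac d{dz}.
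$$
After the substitution $z=x^d$, the exponents of $H$ at infinity are $0$, with multiplicity $p$, and the numbers $d\zeta$ for $\zeta\in\mu_d$, each with multiplicity one \cite[Section 7.1.2]{RS}. The exponents of $V_f$, counted with multiplicity, are among these. Put $U=\sum_\omega U_\omega(f)$.

\begin{lem}\label{lem:top}
If $\Phi(f)\neq\emptyset$, the order on $\Qb^\times/\mu_\infty$ can be chosen so that $U^+=U$.
\end{lem}

\begin{proof}
If all elements of $\Phi(f)$ have the same class, any order will do. Otherwise, reversing the order if necessary, we may assume that the largest class is not $[d]$.

Let $s$ be a dilation of ratio $\zeta\in\mu_d$. Since $sf=f$, \eqref{eq:equiv} gives $sU_\omega(f)=U_{\zeta\omega}(f)$. Hence $sU^+=U^+$, and $\Exp(U^+)$ is stable under $\mu_d$.

Take $\omega\in\Phi^+$ and $D\in\cD_\omega$ that is nonzero on $V_f$. For a grading shifted by $D$, there is an exponent $\rho$ with $D(V_f\cap R_\rho)\neq0$. So $\rho+\omega\in\Exp(U^+)$. We cannot have $\rho+\omega=0$, since this would give $[\omega]=[d]$. Thus $U^+$ has a nonzero exponent, and therefore has all the exponents $d\zeta$. These have multiplicity one in $V_f$. So, for every exponential grading, $U^+$ contains $V_f\cap R_\rho$ for all $\rho\neq0$.

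Now let $D'\in\cD_{\omega'}$ be any element of $\cD$, and use a grading shifted by $D'$. For $\rho\neq0$, the space $V_f\cap R_\rho$ lies in $U^+$, which is stable under $D'$. Moreover, $D'(V_f\cap R_0)\subset V_f\cap R_{\omega'}\subset U^+$. Hence $D'V_f\subset U^+$.
\end{proof}

\begin{lem}\label{lem:roots}
If $\omega,\omega'\in\Delta(f)$ have the same modulus, then $\omega/\omega'\in\pm\mu_d$.
\end{lem}

\begin{proof}
Up to a factor in $\pm\mu_d$, each element of $\Delta(f)$ equals $d$ or $d(\eta-1)$ with $\eta\in\mu_d$. If $|\eta-1|=|\eta'-1|$, then $\eta'=\eta^{\pm1}$, and $\eta^{-1}-1=-\eta^{-1}(\eta-1)$. If $|\eta-1|=1$, then $\eta$ is a primitive sixth root of unity, and $\eta-1=\eta^2\in\mu_d$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hyper}]
If $f$ is an exponential polynomial, every $F(z_i)$ lies in $\bP$ and there is nothing to prove. Otherwise $\Phi(f)\neq\emptyset$, and we choose the order as in Lemma~\ref{lem:top}. By Propositions~\ref{prop:key} and~\ref{prop:const}(1), for $\alpha\in\Qb^\times$,
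$$
f(\alpha)\in\bP\iff\Phi(f(\alpha))=\emptyset\iff\alpha\in Z(U)=Z(U^+).
$$
In particular, this happens for finitely many $\alpha$.

Suppose that no $F(z_i)$ lies in $\bP$, and choose $\alpha_i$ with $\alpha_i^d=z_i$. Then $\alpha_i\notin Z(U^+)$. If $\alpha_i/\alpha_j$ is a quotient of two elements of $\Phi^+$, Lemma~\ref{lem:roots} gives $z_i/z_j=(\pm1)^d$, and the hypothesis forces $i=j$. Proposition~\ref{prop:order} now gives the algebraic independence.

Finally, suppose that no $a_i$ and no $a_i-b_j$ is an integer. Then $H$ is irreducible over $\CC(z)$ \cite[Section 3.2]{Katz}. The nonzero space $U$ is stable under the dilations with ratio in $\mu_d$. So $L_U$ has coefficients in $\Qb(x^d)$ and is a right factor of $H$. It therefore equals $H$ up to a constant. As $H$ has no singular point in $\CC^\times$, the set $Z(U)$ is empty.
\end{proof}

\subsection{Ap\'ery's numbers}

We end with a function that is not given as a hypergeometric series. No differential Galois group has to be computed.

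\begin{cor}
Let
$$
A(x)=\sum_{n\geq0}\Big(\sum_{j=0}^n\binom nj^2\binom{n+j}j^2\Big)\frac{x^n}{n!}.
$$
If $\alpha_1^2,\ldots,\alpha_n^2$ are distinct nonzero algebraic numbers, then $A(\alpha_1),\ldots,A(\alpha_n)$ are algebraically independent over $\bF$.
\end{cor}

\begin{proof}
By Ap\'ery's recurrence, the $E$-function $A$ is annihilated by
$$
L=\delta^4-x(2\delta+1)(17\delta^2+17\delta+5)+x^2(\delta+1)^2 .
$$
The exponents of $L$ at infinity are $0$, twice, and $17\pm12\sqrt2$. They are real, so we can take $m=2$.

We check that $L$ is irreducible. Its monodromy at $0$ is unipotent, and its single-valued solutions are the multiples of $A$. So every right factor of $L$ of positive order kills $A$. The adjoint $L^*$, obtained from $\delta\mapsto-\delta$, equals $L$ with $x$ replaced by $-x$. Its right factors of positive order therefore kill $A(-x)$.

Suppose that $L=L_1L_2$ with factors of positive order. As $A$ is entire and is not a polynomial, $L_A$ has a nonzero exponent. As $L_A$ is defined over $\QQ$, it has both exponents $17\pm12\sqrt2$, and so does $L_2$. Then $L_1$ is regular singular at infinity. But $L_1^*$ kills $A(-x)$, which would then have polynomial growth. This is a contradiction.

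Thus $L_A=L$ is irreducible of order $4$. In particular, $A$ is not an exponential polynomial, since otherwise $L_A$ would have a solution $r(x)e^{\rho x}$ and hence a right factor of order one. Since $L$ has no singular point in $\CC^\times$, Theorem~\ref{thm:main} applies with $S=\{0\}$.
\end{proof}

\end{document}
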